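\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{trm}{Theorem}[section]
\newtheorem{prop}[trm]{Proposition}
\newtheorem{lm}[trm]{Lemma}
\newtheorem{cor}[trm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\K{\mathbb K}
\def\OK{\mathcal O}\def\D{\mathcal D}\def\cS{\mathcal S}\def\cV{\mathcal V}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fm{\mathfrak m}
\def\bx{\mathbf x}\def\bh{\mathbf h}\def\ba{\mathbf a}\def\bm{\mathbf m}
\def\bn{\mathbf n}\def\bp{\mathbf p}\def\br{\mathbf r}\def\bv{\mathbf v}
\def\la{\lessapprox}\def\ga{\gtrapprox}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\area}{area}
\newcommand{\nor}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Quadratic forms with prime variables and prime values]{Linear correlations of
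binary quadratic forms with prime variables and prime values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We evaluate sums
\[
\sum_{n\in\Z^d\cap K}\prod_{i=1}^tF_i(\psi_i(n))
\]
along systems of finite complexity, saving an arbitrary power of the logarithm in the
error term. Each $F_i$ is the von Mangoldt function or counts representations by a
positive definite form $f(x,y)$, and any of $x$, $y$ and $f(x,y)$ may be required to be
prime. Bienvenu treated unrestricted representations, with no rate of convergence.
Already for $t=1$ the result sharpens the asymptotic of Green and Sawhney for primes of
the form $p^2+nq^2$. The main new ingredient is a power-saving Type~$\mathrm I_2$
estimate at level $1/2$, a problem which they left open.
\end{abstract}
\maketitle

\section{Introduction}
Green, Tao and Ziegler \cite{GT,MN,GTZ} counted the prime values of affine-linear
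systems of finite complexity, and Matthiesen \cite{Matt} did the same for values of
positive definite binary quadratic forms. Bienvenu \cite{Bien} merged the two results.
In the notation introduced below, his theorem reads as follows.

\begin{trm}[Bienvenu]\label{old}
If each $F_i$ is the von Mangoldt function or the representation function of a positive
definite binary quadratic form, then
$\sum_{n\in\Z^d\cap K}\prod_iF_i(\psi_i(n))=\beta_\infty\prod_p\beta_p+o(N^d)$.
\end{trm}

Two other lines of work bear on this theorem. The first concerns the error term when all
$F_i$ equal $\Lambda$. After work of Tao and Ter\"av\"ainen \cite{TT}, Leng \cite{Leng}
saved an arbitrary power of $\log N$, using the inverse theorem of \cite{LSS}.

The second concerns primality conditions on a representation. Fouvry and Iwaniec
\cite{FI} counted the primes $x^2+p^2$, and Grimmelt \cite{Gri} proved a three primes
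theorem for them. Green and Sawhney \cite{GS} counted the primes $p^2+nq^2$ with relative
error $O((\log\log N)^2/\log N)$. Achenjang and Woo \cite{AW} extended this to more
linear forms, with the same relative error. As explained in \cite[Section 1.2]{GS}, the
obstacle to a better error term is the lack of Type~$\mathrm I_2$ information at level
$N^{1/2}$.

We supply this information. We then extend Theorem~\ref{old} to representations with
prime variables and prime values, with an error term as strong as Leng's.

\subsection{Preliminaries}
We put $\Lambda(n)=0$ for $n\le0$ and $\Lambda_q(n)=\frac q{\varphi(q)}1_{(n,q)=1}$.
Averages are written $\E$, and $[X]=\Z\cap[1,X]$, $e(x)=e^{2\pi ix}$. A system of
affine-linear forms with integer coefficients has \emph{finite complexity} if the linear
parts $\dot\psi_i$ are nonzero and pairwise non-proportional.

A \emph{weighted representation function} is a function
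\begin{equation}\label{defF}
F(n)=\Lambda(n)^{\epsilon}\sum_{\bx\in\Z^2,\ f(\bx)=n}\ \prod_{j=1}^r\Lambda(\ell_j(\bx)).
\end{equation}
Here $f$ is a positive definite integral binary quadratic form, $\epsilon\in\{0,1\}$,
and $(\ell_1,\dots,\ell_r)$ is a system of finite complexity on $\Z^2$. If $\epsilon=0$
we allow any $r\ge0$, and if $\epsilon=1$ we require $r\le2$. The ordinary representation
function is the case $\epsilon=r=0$.

The local versions of $F$ are defined by
\begin{gather*}
\gamma_p(\bx)=\Lambda_p(f(\bx))^\epsilon\prod_j\Lambda_p(\ell_j(\bx)),\qquad
F^{(p^m)}(b)=p^{-m}\sum_{\substack{\bx\bmod p^m\\ f(\bx)\equiv b\bmod p^m}}\gamma_p(\bx),\\
F^{(\infty)}=\area\{\bx\in\R^2: f(\bx)\le1,\ \dot\ell_j(\bx)\ge0\text{ for all }j\}.
\end{gather*}
For $F=\Lambda$ we put $F^{(p^m)}=\Lambda_p$ and $F^{(\infty)}=1$.

\subsection{The main theorem}
\begin{trm}\label{main}
Let $\Psi=(\psi_1,\dots,\psi_t):\Z^d\to\Z^t$ have finite complexity and linear
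coefficients bounded by $L$. Let $K\subset[-N,N]^d$ be a convex body with
$\Psi(K)\subset[0,N]^t$. Let each $F_i$ be $\Lambda$ or a weighted representation
function. Then for every $A>0$,
\begin{equation}\label{maineq}
\sum_{n\in\Z^d\cap K}\prod_{i=1}^tF_i(\psi_i(n))
=\beta_\infty\prod_p\beta_p+O\bigl(N^d(\log N)^{-A}\bigr),
\end{equation}
where the product is taken in increasing order of $p$ and
\[
\beta_\infty=\Vol(K)\prod_iF_i^{(\infty)},\qquad
\beta_p=\lim_{m\to\infty}\E_{a\in(\Z/p^m\Z)^d}\prod_iF_i^{(p^m)}(\psi_i(a)).
\]
The implied constant depends only on $A,d,t,L$ and the $F_i$.

Suppose in addition that $\epsilon=0$ in each weighted representation function, and that
\begin{equation}\tag{Z}
\text{for some $\sigma<1$, no Dirichlet $L$-function vanishes in $\Re s>\sigma$.}
\end{equation}
Then the error term is $O(N^{d-c})$ for some $c>0$ depending on $\sigma,d,t,L$ and the
$F_i$.
\end{trm}

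Formula \eqref{maineq} is unconditional. The additional condition on $\epsilon$ holds
throughout Theorem~\ref{old}, and (Z) is the main result of the preprint \cite{OAI}.

\subsection{Prime values of a form at prime arguments}
The case $d=t=1$ gives the following improvement of the error term of Green and Sawhney.

\begin{cor}
For every positive definite $f$ and every $A>0$,
\[
\sum_{f(x,y)\le N}\Lambda(x)\Lambda(y)\Lambda(f(x,y))=c_fN+O\bigl(N(\log N)^{-A}\bigr),
\]
where $c_f=\area\{f\le1,\ x,y\ge0\}\prod_p\E_{x,y\bmod p}
\Lambda_p(x)\Lambda_p(y)\Lambda_p(f(x,y))$.
\end{cor}

\subsection{Progressions and sums of primes of the form $p^2+4q^2$}
\begin{cor}
Let $F(n)=\Lambda(n)\sum_{x^2+4y^2=n}\Lambda(x)\Lambda(y)$. For $k\ge2$ and $A>0$,
\begin{align*}
\sum_{a,b\ge1,\ a+(k-1)b\le N}\ \prod_{i=0}^{k-1}F(a+ib)&=c_kN^2+O(N^2(\log N)^{-A}),\\
\sum_{n_1+n_2+n_3=N}F(n_1)F(n_2)F(n_3)&=\mathfrak S(N)N^2+O(N^2(\log N)^{-A}).
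\end{align*}
Here $c_k>0$, and $\mathfrak S(N)\gg1$ whenever $N\equiv15\bmod24$ and $5\nmid N$.
\end{cor}
\begin{proof}[Proof assuming Theorem~\ref{main}]
Appendix~\ref{appA} shows that $\beta_p=1-t\chi_{-4}(p)/p+O(p^{-2})$, so we only need to
check that each $\beta_p$ is positive. By Hensel's lemma, $F^{(p^m)}=F^{(p)}$ for odd
$p$. For $m\ge3$, the function $F^{(2^m)}$ is a fixed multiple of the indicator of
$5\bmod8$. The support of $F^{(p)}$ is $\{2\}$ for $p=3$ and $\{\pm2\}$ for $p=5$. For
$p\ge7$ it has at least $p-3$ elements, by the Cauchy--Davenport theorem, and so every
residue is a sum of three of them. This settles the second sum. For the first, consider
$b\equiv0\bmod 8p$.
\end{proof}

\subsection{Limits of the method}
We do not know \eqref{maineq} when $\epsilon=1$ and $r\ge3$, nor when the factor
$\Lambda(n)$ in \eqref{defF} is replaced by $\Lambda(n+h)$. Green and Sawhney also ask for
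a Type~I estimate at level $N^{1/2}$ with arbitrary coefficients, which we do not obtain.
The implied constant in \eqref{maineq} relies on Siegel's theorem.

\subsection{Overview of the strategy}
Section~\ref{sec2} reduces Theorem~\ref{main} to the Gowers uniformity of $F$ minus a sum
of periodic functions. Section~\ref{sec3} proves this uniformity, without an inverse
theorem, in three steps.

First, we show that a bilinear bias in the dual function of $g$ lowers the degree of the
Gowers norm detecting $g$. Degree lowering and the use of dual functions follow ideas of
Peluse and Prendiville \cite{PP}. We also insert a prime factor into a variable, in the
spirit of K\'atai's use \cite{Kat} of the Tur\'an--Kubilius inequality.

Second, we remove the factors $\Lambda(\ell_j)$ by Type~II estimates in a quadratic
field. This is the method of \cite{GS}, and it rests on concatenation
\cite{TZ,PP,KKL}.

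Third, we treat the one sum that escapes these estimates. A model for it is
$\sum g_1(\Re wz)g_2(\Im wz)$, over Gaussian integers $w,z$ of the same size $Z$. We apply
Cauchy--Schwarz while fixing both $\Im wz$ and the class of $(w,z)$ modulo an auxiliary
integer $2t$. The resulting pairs are $m\pm ta$, and the equation linking $m$ and $a$
does not involve $t$. Averaging over $t$ therefore samples $g_1$ along parabolas. For $t$
just below $Z^{2/3}$ we can prove that these parabolas are well spread, by counting
Lagrangian planes in a lattice of rank four. This step is the main novelty.

The appendices contain the local computations, the concatenation lemma and the counting
lemma.

\section{Proof of Theorem~\ref{main}}\label{sec2}
\subsection{Conventions}
Throughout, $N$ is large and $N^{-c_0}\le\delta\le(\log N)^{-C_1}$, where $c_0$ and
$1/C_1$ are sufficiently small. We write $X\la Y$ for $X\le\delta^{-C}Y$, where $C$
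depends on the fixed data but not on $c_0,C_1$. The letter $\eta$ denotes a sufficiently
high fixed power of $\delta$, not always the same.

For a function $H$ of independent, finitely valued random variables $y_1,\dots,y_k$, put
\[
\nor H_\square^{2^k}=\E\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}
H(y_1^{\omega_1},\dots,y_k^{\omega_k}),
\]
where $y_j^0,y_j^1$ are independent copies of $y_j$ and $\mathcal C$ is conjugation. If
$|B_j|\le1$ and $B_j$ does not depend on $y_j$, repeated Cauchy--Schwarz gives
\begin{equation}\label{box}
|\E HB_1\cdots B_k|\le\nor H_\square .
\end{equation}
For a real function $g$ and probability measures $\mu_j$ on a finite abelian group $G$,
put $\nor g_{\mu_1,\dots,\mu_k}^{2^k}=\E_{x\in G}\nor{g(x+y_1+\dots+y_k)}_\square^{2^k}$,
where $y_j$ has law $\mu_j$. This does not decrease when a measure is appended. With $k$
uniform measures it is the Gowers norm $\nor g_{U^k(G)}$. The uniform measure on
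$\{b,2b,\dots,Hb\}$ is written $b[H]$. For $g$ on $\Z$, we let $\nor g_{U^k[Y]}$ be the
norm of $g1_{[-Y,Y]}$ on $\Z/\lceil5Y\rceil\Z$. We also put
\[
\nor g_*=\frac1N\max_{X\le N,\,b,\,q}\Bigl|\sum_{n\in[X],\ n\equiv b\bmod q}g(n)\Bigr|,
\qquad \Delta_hg(x)=g(x+h)\overline{g(x)} .
\]

Call a function of positive integers, or of ideals, \emph{tame} if it is bounded by
$(\tau(n)\log N)^{O(1)}$. Fix $j$ and take $C_1$ large. By the moment bounds for $\tau$,
deleting the values larger than $1/\delta$ in modulus changes a tame function by at most
$\delta^j$ in the normalised $L^j$ norm. By H\"older's inequality, such norms control the
Gowers norms and the multilinear sums below. Hence our statements with polynomial losses
extend from $1$-bounded to tame functions, and we use this freely.

The following concatenation lemma is proved in Appendix~\ref{appB}.

\begin{lm}\label{concat}
Fix $m,L\ge1$. Let $G=\Z/M\Z$ with $M\ll N$, and let $D,H$ be positive integers with
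$\delta M\le DH\le M$ and $D\le H^L$. Let $(b_1,\dots,b_m)$ be a random integer vector
with $0<|b_j|\le D$ and $\mathbb P(b_j=b)\le1/(\delta D)$ for all $j,b$. If
$g:G\to[-1,1]$ satisfies $\E\nor g_{b_1[H],\dots,b_m[H]}\ge\delta$, then
$\nor g_{U^k(G)}\ga1$ for some $k=k(m,L)$.
\end{lm}

\subsection{The periodic model}
Let $F$ be $\Lambda$ or as in \eqref{defF}, and let $m_p=\E_{b\bmod p}F^{(p)}(b)$. If
$m_p=0$ for some $p$, then every contributing $\bx$ makes one of the arguments of
$\Lambda$ in \eqref{defF} a power of $p$. In that case
$\sum_{n\le N}F(n)\le N^{1/2+o(1)}$ and $\beta_p=0$, so the theorem is trivial. We
therefore assume that all $m_p$ are positive. In particular $f$ is primitive if
$\epsilon=1$. Put
\[
u_p=\frac{F^{(p)}}{m_p}-1,\qquad
u_{p^j}=\frac{F^{(p^j)}-F^{(p^{j-1})}}{m_p}\quad(j\ge2),\qquad
u_q=\prod_{p^j\|q}u_{p^j},
\]
and $c_F=F^{(\infty)}\prod_pm_p$. Define
\[
F_Q^\sharp(n)=1_{n\ge1}\,c_F\sum_{q\le Q}u_q(n),\qquad
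\mathcal M(b,q)=\frac{c_F}q\sum_{q'\mid q}u_{q'}(b).
\]
For $F=\Lambda$ this is Heath-Brown's approximant \cite{HB2}. For $F$ as in \eqref{defF},
let $F^\flat_R$ be obtained by replacing each $\Lambda(\ell_j(\bx))$ by
$\Lambda_R^\sharp(\ell_j(\bx))$. For $F=\Lambda$, let $F_R^\flat=\Lambda$.

Call $Q$ \emph{admissible} if $Q\le(\log N)^{A}$ for some fixed $A$. Under the additional
hypotheses of Theorem~\ref{main}, we instead allow $Q\le N^c$ for a small enough $c>0$.
The next lemma is proved in Appendix~\ref{appA}.

\begin{lm}\label{model}
Let $Q$ be admissible, $q\le R\le Q$ and $X\le N$. Then $F_Q^\sharp$ is tame, and
\begin{gather}
\sum_{n\in\Z^d\cap K}\prod_iF^\sharp_{i,Q}(\psi_i(n))
=\beta_\infty\prod_p\beta_p+O(Q^{-1/2}N^d),\label{m1}\\
\nor{F_Q^\sharp-F_R^\sharp}_{U^k[N]}^{2^k}\ll_kR^{-1/2},\label{m2}\\
\sum_{n\in[X],\ n\equiv b\bmod q}\bigl(F_R^\flat(n)-F_Q^\sharp(n)\bigr)\ll qR^{-1/2}N.\label{m3}
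\end{gather}
\end{lm}

\subsection{Reduction of the main theorem}
\begin{trm}\label{unif}
For each $F$ and $k\ge2$ there are $c,C>0$ such that
$\nor{F-F_Q^\sharp}_{U^k[N]}\le Q^{-c}$ for all large $N$ and all admissible
$Q\ge(\log N)^C$.
\end{trm}

\begin{proof}[Proof of Theorem~\ref{main} assuming Theorem~\ref{unif}]
We first recall the generalised von Neumann argument. Suppose that real $1$-bounded
functions $g_j$ satisfy $|\sum_{n\in\Z^d\cap K}\prod_jg_j(\psi_j(n))|\ge\delta N^d$. Fix
$i$. For $j\neq i$ choose a bounded vector $v_j$ with
$\dot\psi_j(v_j)=0\ne\dot\psi_i(v_j)$, and choose $v_i$ with $\dot\psi_i(v_i)\neq0$.
Shifting $n$ by $\sum h_jv_j$ with $h_j\in[\eta N]$ changes the sum by $O(\eta N^d)$. By
\eqref{box} and Lemma~\ref{concat} with $D=O(1)$, we get $\nor{g_i}_{U^k[N]}\ga1$ for some
bounded $k$.

Take $\delta=(\log N)^{-A}$ with $A\ge C_1$, or $\delta=N^{-c_0}$ under the additional
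hypotheses. Let $Q$ be a large fixed power of $1/\delta$. The points where some $\psi_i$
vanishes contribute at most $N^{d-1+o(1)}$. By the above and Theorem~\ref{unif}, we may
replace each $F_i$ in turn by $F_{i,Q}^\sharp$ at a cost of $O(\delta N^d)$. Now apply
\eqref{m1}.
\end{proof}

\section{Proof of Theorem~\ref{unif}}\label{sec3}
We shall often remove a convex cutoff by \emph{tiling}. Suppose that
$\E_w|\sum_{z\in\Omega_w}H(w,z)|\ge\delta Z^m$. Here $|H|\le1$, the variable $z$ runs over
a fixed lattice in $\R^m$, the $\Omega_w$ are convex subsets of $\{|z|\le Z\}$, and
$Z\ge\delta^{-3}$. Tile with cubes of side $\delta^2Z$. The cubes meeting
$\partial\Omega_w$ contain $O(\delta^2Z^m)$ points, so some cube $S$ satisfies
$\E_w|\sum_{z\in S}H(w,z)|\ga Z^m$.

\subsection{Correlation sequences}
A \emph{correlation sequence} of complexity at most $s$ on $\Z^m$ is a convex combination
of functions
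\begin{equation}\label{corr}
x\mapsto\E_{u\in G}\,g_0(u)\prod_{i=1}^sg_i(u+P_i(x)).
\end{equation}
Here $G$ is a finite abelian group, $g_i:G\to\C$ is $1$-bounded, and $P_i:\Z^m\to G$ has
vanishing differences of order $s+1$. These sequences are closed under conjugation,
products and polynomial substitutions. The new complexity depends only on the old
complexities and on the degree of the substitution. Characters of finite order, and hence
indicators of cosets of finite index subgroups, have complexity one. All correlation
sequences below have bounded complexity.

For $g:[N]\to[-1,1]$, viewed on $G=\Z/\lceil5N\rceil\Z$, the \emph{dual function}
\[
\D_kg(n)=\E_{u\in G^k}\prod_{\omega\in\{0,1\}^k\setminus\{0\}}g(n+\omega\cdot u)
\]
is a correlation sequence on $\Z$. Indeed $n+\omega\cdot u=\omega\cdot(u+ne_i)$ whenever
$\omega_i=1$.

The next lemma is a version of a lemma of Frantzikinakis, Host and Kra \cite{FHK}. It is
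proved by Bergelson's PET induction \cite{Ber}.

\begin{lm}\label{pet}
If $\phi$ has complexity at most $s$ and $k$ is large in terms of $s$, then
\[
|\E H(y_1,\dots,y_k)\phi(y_1+\dots+y_k)|\le\nor H_\square
\]
for all $H$ and all independent, finitely valued $y_j\in\Z^m$.
\end{lm}
\begin{proof}
We may assume that $\phi$ is given by \eqref{corr}, with the constant maps absorbed into
$g_0$. Let $w_j$ be the number of classes of $P_i$ of degree exactly $j$, modulo maps of
lower degree. We induct on $(\dots,w_2,w_1)$ in lexicographic order, allowing $k$ to be
large in terms of this vector and the number of maps. If there are no maps, use
\eqref{box}.

Otherwise let $P_1$ have least degree. By Cauchy--Schwarz in $u,y_1,\dots,y_{k-1}$, the
square of our average is at most
\[
\E\,H(y_1,\dots,y_{k-1},y)\overline{H(y_1,\dots,y_{k-1},y')}\,
\phi_{y,y'}(y_1+\dots+y_{k-1}),
\]
where $y,y'$ are independent copies of $y_k$. After translating $u$, the function
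$\phi_{y,y'}$ has the form \eqref{corr} with the maps $P_i(x+y)-P_1(x)$ and
$P_i(x+y')-P_1(x)$. The classes of degree above $\deg P_1$ are unchanged, and there is one
class fewer in degree $\deg P_1$. The induction hypothesis and H\"older's inequality
complete the proof.
\end{proof}

As a result, a correlation sequence hardly notices a congruence condition to a random
prime modulus.

\begin{lm}\label{sample}
Let $\phi$ be a correlation sequence on $\Z^m$. There is $c>0$, depending only on $m$ and
the complexity, with the following property. Let $2\le P\le M^c$, and let $p$ range over a
set of $\gg P/\log P$ primes in $(P,2P]$. Let $L_p\subset\Z^m$ be a subgroup of index $p$,
and let $\Omega_p\subset[-M,M]^m$ be convex. Then
\[
\E_p\Bigl|\sum_{x\in\Z^m\cap\Omega_p}(p1_{L_p}(x)-1)\phi(x)\Bigr|\ll P^{-c}M^m.
\]
\end{lm}
\begin{proof}
Put $v_p=p1_{L_p}-1$. The left side equals $\sum_xH(x)\phi(x)$, where
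$H=\E_p\varepsilon_p1_{\Omega_p}v_p$ and $|\varepsilon_p|=1$. Shift $x$ by
$y_1+\dots+y_k$ with $y_j\in[M]^m$. By Lemma~\ref{pet}, it suffices to save a power of
$P$ in the average of $\prod_\omega\mathcal C^{|\omega|}H(x+\sum_jy_j^{\omega_j})$ over
$|x|\ll M$ and the $y_j^i$.

Expand this in tuples of primes $(p_\omega)$. Each tuple gives a sum of a periodic
function over a convex body. Its contribution is bounded by the mean of that function,
plus $O(P^{2^{k+1}}/M)$. The mean factors over the distinct primes of the tuple. A prime
occurring once gives the factor $0$. A prime occurring $j\ge2$ times gives $O(P^{j-2})$,
because $\E|v_p|\le2$, $|v_p|\le p$, and two distinct vertices of the cube are independent
modulo $p$. Finally, $j$ given entries of the tuple coincide with probability
$O((\log P/P)^{j-1})$. The average is therefore
$\ll P^{-1}(\log P)^{2^k}+P^{2^{k+1}}/M$.
\end{proof}

\begin{lm}\label{collapse}
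Let $\psi$ be a correlation sequence on $\Z$, and put
\[
E(U,V)=\frac1U\sum_{a\in[U]}\Bigl|\frac1V\sum_{b\in[V]}\psi(ab)\Bigr|^2 .
\]
If $1\le U\le V$ and $E(U,V)\ge\delta$, then
$|\sum_{n\in[X],\,q\mid n}\psi(n)|\ga UV$ for some $q\la1$ and $X\le UV$.
\end{lm}
\begin{proof}
Suppose that $U$ is large. Let $P=U^c$ with $c$ small, and let $p$ range over the primes
in $(P,2P]$. The summand in $E$ is a correlation sequence in $a$. By Lemma~\ref{sample},
we may replace $a$ by $pa$ with $a\in[U/p]$ and average over $p$. Next apply the lemma to
$b\mapsto\psi(ab)$ with $\Omega_p=[1,pV]$, for each $a\le U/P$. This gives
\[
E(U,V)=\E_pE(U/p,pV)+O(U^{-c'}).
\]
Choose the best $p$ and repeat until the first argument drops below $\delta^{-C}$. It is
at least halved at each step, so the errors total $O(\delta^{Cc'})$. For large $C$ we
reach $E(U',V')\ge\delta/2$ with $U'\le\delta^{-C}$ and $U'V'=UV$. Some $q\in[U']$ then has
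the required property.
\end{proof}

\subsection{Degree lowering}
\begin{prop}\label{lower}
Let $k\ge2$, $g:[N]\to[-1,1]$ and $\phi=\D_kg$. Let $C_0$ be large in terms of $k$.
Suppose that either $\nor\phi_*\ge\delta$, or
\begin{equation}\label{typeII}
\sum_{a\in[U]}\Bigl|\sum_{b\in[V]}\beta(b)\phi(ab)\Bigr|\ge\delta N,
\qquad\text{where }|\beta|\le1,\quad UV\asymp N,\quad U,V\ge\delta^{-C_0}.
\end{equation}
Then $\nor g_{U^{k-1}[N]}\ga1$ if $k\ge3$, and $\nor g_*\ga1$ if $k=2$.
\end{prop}
\begin{proof}
Suppose that $\nor\phi_*\ge\delta$, the maximum being attained at $X,b_0,q$, so that
$q\la1$. Lemma~\ref{sample} with $P=\delta^{-C}$, applied to $1_{b_0+q\Z}\phi$, gives
\[
\E_p\,p\Bigl|\sum_{b\in[X/p],\ pb\equiv b_0\bmod q}\phi(pb)\Bigr|\ge\delta N/2.
\]
Restrict $b$ to one class modulo $q$ and tile. This gives \eqref{typeII} with $U=2P$ and
with $\delta$ replaced by a power that does not depend on $C$. As $C$ may be taken large,
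it suffices to treat \eqref{typeII}. That hypothesis is a statement about a bilinear form,
so we may assume that $U\le V$.

\emph{Step 1: making one variable small.} Let $P=\delta^{-C}$. Apply Cauchy--Schwarz to
\eqref{typeII}, then Lemma~\ref{sample} to the correlation sequence
$a\mapsto|\E_b\beta(b)\phi(ab)|^2$, and then Cauchy--Schwarz in $b$. We obtain
\[
\E_{p,p'}\E_{a\in[U/P]}\bigl|\E_{b\in[V]}\phi(pab)\phi(p'ab)\bigr|\gg\delta^4 .
\]
Thus Lemma~\ref{collapse} applies to $n\mapsto\phi(pn)\phi(p'n)$ for a proportion $\ga1$
of the pairs $(p,p')$. By the pigeonhole principle we may fix $p'$, the modulus $q$, and
the endpoint $X$ up to $\eta UV/P$. Taking $\phi(p'b)1_{q\mid b,\,b\le X}$ as the new
$\beta(b)$ and renaming the lengths, we reach
\begin{equation}\label{small}
\E_{a\in[U]}|\E_{b\in[V]}\beta(b)\phi(ab)|\ge\delta_1,\qquad U=2P,\quad UV\asymp N.
\end{equation}
Here $\delta_1$ is a power of $\delta$ independent of $C$, because $\log P\le1/\delta$. So
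we may assume that $U\la1$, while $U$ exceeds any prescribed power of $1/\delta_1$.

\emph{Step 2: finding a frequency.} Extend $\beta$ by zero outside $[V]$ and expand
$\phi=\D_kg$. For $i<k$, substitute $b\mapsto b+s_i$ and $u_i\mapsto u_i-as_i$, with
$s_i\in[V]$. Apart from $\beta$ and the factor with $\omega=e_k$, every factor is
independent of some $s_i$. By \eqref{box},
\[
\E_a\E_{\bh,h}\Bigl(\frac1V\sum_b\Delta_h\Delta_\bh\beta(b)\Bigr)
\E_{x\in G}\Delta_{ah}\Delta_{a\bh}g(x)\gg\delta_1^{2^{k-1}}.
\]
Here $h$ and the entries of $\bh\in\Z^{k-2}$ are independent, and each is a difference of
two random elements of $[V]$. The bracket equals $\int_0^1e(\xi h)\,d\mu_\bh(\xi)$, where
$\mu_\bh$ is a positive measure of mass at most one that does not depend on $a$. Put
$\rho=\delta_1^{2^k}$. Then, with probability at least $\rho$, the vector $\bh$ admits a
$\xi$ such that
\begin{equation}\label{freq}
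\E_{a\in[U]}\E_{x\in G}\bigl|\E_{s\in[V]}e(\xi s)\Delta_{a\bh}g(x+as)\bigr|^2\ge\rho.
\end{equation}

\emph{Step 3: the frequency lies on a major arc.} Put
$w_a(x)=\E_he(\xi h)\Delta_{a\bh}g(x+ah)$ for $a\in[U]$, and $w_a=0$ otherwise. Then
\begin{equation}\label{quasi}
w_a(x+aj)=e(-\xi j)w_a(x)+O(|j|/V).
\end{equation}
Moreover \eqref{freq} reads $\E_{a,x}w_a(x)\prod_{i=1}^mg(x+ac_i)\ge\rho$, where
$m=2^{k-2}$ and the $c_i$ are integers. Substitute $a\mapsto a+\sum y_i$ and
$x\mapsto x-\sum c_iy_i$, with $y_i\in[U]$, and apply \eqref{box}. The terms in which
$y_i^0=y_i^1$ for some $i$ contribute $O(1/U)$. Hence there is a cube
$a_\omega=a+\sum_iy_i^{\omega_i}$ in $[U]$, with nonzero sides, and there are shifts
$x_\omega$, such that
\[
\Bigl|\E_x\prod_{\omega\in\{0,1\}^m}\mathcal C^{|\omega|}w_{a_\omega}(x+x_\omega)\Bigr|
\gg\rho^{2^m}.
\]
Let $\Pi=\prod_\omega a_\omega$ and $q=\Pi\sum_\omega(-1)^{|\omega|}/a_\omega$. The integer
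$q$ is nonzero, because the $m$th derivative of $1/a$ has constant sign for $a>0$. Also
$|q|\la1$. Translating $x$ by $\Pi$ and using \eqref{quasi}, we find that
$\nor{q\xi}_{\R/\Z}\la1/N$.

\emph{Step 4: conclusion.} By Parseval's identity, the left side of \eqref{freq} is
\[
\E_a\sum_{\theta\in\widehat G}|\widehat{\Delta_{a\bh}g}(\theta)|^2\,
|\E_se((\xi+a\theta)s)|^2 .
\]
The terms with $\nor{\xi+a\theta}_{\R/\Z}>1/(\rho V)$ contribute at most $\rho^2$. Every
other $\theta$ satisfies $\nor{q'\theta}_{\R/\Z}\la1/N$ for some positive integer
$q'\la1$, and $\widehat G$ contains $\la1$ such frequencies. Fix $a$ and $\theta$ by the
pigeonhole principle. The law of $a\bh$ is $\la$ the uniform measure on $G^{k-2}$, so
\[
\E_{\bh\in G^{k-2}}|\widehat{\Delta_\bh g}(\theta)|^2\ga1.
\]
If $k\ge3$, the left side is at most $\nor g_{U^{k-1}(G)}^{2^{k-1}}$. This follows from
the Gowers--Cauchy--Schwarz inequality, since the $U^{k-1}$ norm is unchanged by linear
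phases. If $k=2$, partial summation gives $\nor g_*\ga1$.
\end{proof}

\subsection{Linear and bilinear sums in the plane}\label{plane}
Fix an imaginary quadratic field $\K\subset\C$ with ring of integers $\OK$, and an ideal
$\fa$. Let $\fb$ range over fixed integral representatives of the ideal classes, including
$\OK$, and put $\fc=\fa\fb^{-1}$. Fix nonzero, pairwise non-proportional linear forms
$\lambda_1,\dots,\lambda_r:\fa\to\Z$ with $r\ge2$, and extend them to $\K$. We study
\[
\Theta(\zeta)=\phi(\zeta)\prod_{j=1}^rg_j(\lambda_j(\zeta)),
\]
where $\phi$ is a correlation sequence on $\fa$ and $g_j:\Z\to[-1,1]$. Our sums involve
only $|\zeta|\ll\sqrt N$, and we choose $Y\asymp\sqrt N$ so that
$|\lambda_j(\zeta)|\le Y$ in all of them.

We say that $\Theta$ has \emph{linear bias} $\delta$ if
$|\sum_{\zeta\in\fa\cap\Omega}\Theta(\zeta)|\ge\delta N$ for some convex set $\Omega$ on
which $|\zeta|\ll\sqrt N$. It has \emph{bilinear bias $\delta$ at scale $W$} if, for some
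$\fb$, some $1$-bounded $\beta$ and some $Z\asymp\sqrt N/W$,
\begin{equation}\label{bil}
\sum_{w\in\fb,\ 0<|w|\le W}\Bigl|\sum_{z\in\fc,\ |z|\le Z}\beta(z)\Theta(wz)\Bigr|\ge\delta N.
\end{equation}
The next result is a variant of the Type~II estimates of \cite{GS,AW} that allows the
factor $\phi$.

\begin{prop}\label{control}
Fix $\kappa>0$, and let $C_0$ be large. Suppose that $\Theta$ has linear bias $\delta$, or
bilinear bias $\delta$ at a scale $W\in[\delta^{-C_0},N^{1/4-\kappa}]$. Then
$\nor{g_j}_{U^k[Y]}\ga1$ for every $j$, for some bounded $k$.
\end{prop}
\begin{proof}
By symmetry take $j=1$. Choose nonzero $c_i\in\K$ with $\lambda_i(c_i)=0$ and
$c_i\bar\fb\subset\fc$.

In the bilinear case, discard $w$ if $|w|<\eta W$, or if $w\in n\fb$ for an integer
$n>1/\eta$, or if more than $1/\eta$ elements of $\fb$ have modulus $|w|$. This removes
$\ll\eta(\log N)^{O(1)}W^2$ elements. By Cauchy--Schwarz,
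\[
\E_{w,w'}\Bigl|\sum_{|z|\le Z}\Theta(wz)\overline{\Theta(w'z)}\Bigr|\gg\delta^2Z^2 .
\]
Apart from $g_1(\lambda_1(wz))$ and a correlation sequence, each factor of the summand is
invariant under translating $z$ by one of the vectors $c_i\bar w$ ($i\ge2$) or
$c_i\bar w'$ ($i\ge1$). List these vectors, followed by enough copies of $c_2\bar w$, as
$v_1,\dots,v_m$. Shift $z$ by $\sum h_iv_i$, with $h_i\in[H]$ and
$H=\lfloor\eta Z/W\rfloor$, at a cost of $O(\eta Z^2)$. For fixed $z$, remove the invariant
factors by \eqref{box}. Then remove the translates of the correlation sequence by
Lemma~\ref{pet}, applied in the remaining $h_i$.

The form $z\mapsto\lambda_1(wz)$ has size $\ga W$ and content $\la1$, so it takes each
value $\la Z/W$ times. It follows that, on $\Z/\lceil5Y\rceil\Z$,
\[
\E_{w,w'}\nor{g_11_{[-Y,Y]}}_{b_1[H],\dots,b_m[H]}\ga1,\qquad b_i=\lambda_1(wv_i)\ll W^2.
\]
Each $b_i$ is either a fixed nonzero multiple of $|w|^2$, or a linear form in $w'$ of size
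$\ga W$ and content $\la1$. So it takes any given value with probability $\la W^{-2}$. In
particular we may discard the pairs for which some $b_i$ vanishes. Since $H\ge N^\kappa$,
Lemma~\ref{concat} applies.

In the linear case we run the same argument with $w=W=1$ and no $w'$.
\end{proof}

\subsection{The balanced range}
From here until Section~\ref{end} we take $r=2$. In this subsection $\delta=Z^{-\theta}$
for a small fixed $\theta>0$, so that $Z^{o(1)}\la1$. The exponents implicit in $\la$ do
not depend on $\theta$.

We have $\lambda_2(\zeta)=\lambda_1(\iota_0\zeta)$ for some
$\iota_0\in\K\setminus\mathbb Q$. Let $\iota\in\OK$ be a nonzero integer multiple of
$\iota_0$. Put $\fb^*=\{z\in\K:\lambda_1(z\fb)\subset\Z\}$, a fractional ideal containing
$\fc$. On the $\OK$-module $\cV=\fb\times\fb^*$ define
\[
q(w,z)=\lambda_1(wz),\qquad\ip ma=q(m+a)-q(m)-q(a).
\]
In dual bases $q=w_1z_1+w_2z_2$, and we give $\cV$ the Euclidean norm in these
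coordinates. Multiplication by $\iota$ is self-adjoint. For $m=(w,z)$, the number
$\ip m{\iota m}$ is a fixed nonzero multiple of $\lambda_2(wz)$.

The following count is proved in Appendix~\ref{appC}.

\begin{lm}\label{count}
Let $B=\delta^{-1}Z^{1/3}$, and let $\cS$ be the set of $(m,a)\in\cV^2$ with $|m|\le Z$,
$|a|\le B$ and $\ip m{\iota a}=0$. Then $|\cS|\ll Z^3B^3$. One can remove
$O(\delta^3Z^3B^3)$ elements of $\cS$ so that the number $\mathcal W(n_0,n_1,n_2)$ of
remaining pairs with $(q(m),\ip ma,q(a))=(n_0,n_1,n_2)$ satisfies
\[
\sum_{n_0,n_1,n_2}\mathcal W(n_0,n_1,n_2)^2\la Z^3B^3 .
\]
\end{lm}

\begin{prop}\label{balanced}
Let $\phi$ be a correlation sequence on $\fb\times\fc$, let $\Omega\subset\{|m|\le Z\}$ be
convex, and let $g_1,g_2:\Z\to[-1,1]$. If
\[
\Bigl|\sum_{(w,z)\in(\fb\times\fc)\cap\Omega}
g_1(\lambda_1(wz))\,g_2(\lambda_2(wz))\,\phi(w,z)\Bigr|\ge\delta Z^4,
\]
then $\nor{g_j}_{U^k[Y]}\ga1$ for $j=1,2$. Here $k$ is bounded and $Y$ is any large fixed
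multiple of $Z^2$.
\end{prop}
\begin{proof}
By symmetry take $j=1$, and assume that $g_1$ is supported on $[-Y,Y]$. Put $T=Z/B$ and
$\Phi(m)=1_\Omega(m)g_1(q(m))\phi(m)$. For an integer $t\in(T,2T]$, group the points
$m=(w,z)$ according to the value of $\lambda_2(wz)$ and the class of $m$ modulo
$2t(\fb\times\fc)$. The class determines the value modulo $2t$, so there are $O(Z^2T^3)$
groups. Two points of one group have the form $m\pm ta$, with $m,a\in\fb\times\fc$ and
$(m,a)\in\cS$. Apply Cauchy--Schwarz and then average over $t$:
\[
\sum_{(m,a)}\bigl|\E_t\Phi(m+ta)\overline{\Phi(m-ta)}\bigr|
\gg\frac{\delta^2Z^8}{Z^2T^3}=\delta^2Z^3B^3 .
\]
We may restrict to the pairs retained in Lemma~\ref{count}.

For fixed $(m,a)$, the cutoffs restrict $t$ to an interval. The other factors form a
correlation sequence in $t$, multiplied by
\[
H_{\bn}(t)=g_1(n_0+n_1t+n_2t^2)\,g_1(n_0-n_1t+n_2t^2),\qquad\bn=(q(m),\ip ma,q(a)).
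\]
Shift $t$ by $y_1+\dots+y_l$, with $y_i\in[\eta T]$. By Lemma~\ref{pet}, the average over
$t$ is at most $\Xi(\bn)+O(\eta)$, where
$\Xi(\bn)=\E_t\nor{H_\bn(t+y_1+\dots+y_l)}_\square$. Thus
$\sum\mathcal W\,\Xi\ga Z^3B^3$. By Cauchy--Schwarz and Lemma~\ref{count},
$\sum\Xi^2\ga Z^3B^3$, where $\bn$ runs over the box $n_0\ll Z^2$, $n_1\ll ZB$,
$n_2\ll B^2$. This box has $\asymp Z^3B^3$ points. By H\"older's inequality and
positivity,
\[
\E_{t,y_i^0,y_i^1}\ \E_{n_1,n_2}\ \E_{n_0\in\Z/M\Z}\
\prod_{\omega\in\{0,1\}^l}\prod_\pm g_1(n_0\pm n_1t_\omega+n_2t_\omega^2)\ga1,
\]
where $t_\omega=t+\sum_iy_i^{\omega_i}$ and $M\asymp Z^2$ is large enough.

Fix $n_2$ and the $t_\omega$, and put $x=n_0+n_1t_{\mathbf 0}+n_2t_{\mathbf 0}^2$. The
factors other than $g_1(x)$ are translates of $g_1(x-b_in_1)$, where $b_i$ runs over the
numbers $t_{\mathbf 0}+t_\omega$ and, for $\omega\ne\mathbf 0$, $t_{\mathbf 0}-t_\omega$.
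Substitute $n_1\mapsto n_1+\sum h_i$ and $x\mapsto x+\sum b_ih_i$, with $h_i\in[H]$ and
$H=\lfloor\eta ZB\rfloor$. Then \eqref{box} gives $\E\nor{g_1}_{b_1[H],b_2[H],\dots}\ga1$.
Each $b_i$ is a nonconstant linear form in $t$ and the $y_i^j$. So it is $O(T)$, and it
takes each value with probability $\la1/T$. Discard the choices for which some $b_i$
vanishes, and apply Lemma~\ref{concat}.
\end{proof}

For large $P$ there are $\gg P/\log P$ primes $p\in(P,2P]$ of the form $|\pi_p|^2$ with
$\pi_p\in\OK$. Averaging over these primes, put
\[
\nu(w)=\E_p\,p\,1_{\pi_p\fb}(w).
\]
This weight turns a balanced sum into an unbalanced one. Let $S_1,S_2$ be squares inside
discs about $0$ of radii $W_0\ge N^{1/8}$ and $Z_0\ge1$, with $W_0Z_0\ll\sqrt N$. Let
$\fc'\subset\fc$ have finite index, and let $P\le N^{1/8}$. For any $\delta$ as in
Section~\ref{sec2},
\begin{equation}\label{unbal}
\Bigl|\sum_{w\in\fb\cap S_1}\sum_{z\in\fc'\cap S_2}\nu(w)\Theta(wz)\Bigr|\ge\delta N
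\ \Longrightarrow\ \Theta\text{ has bilinear bias $\ga1$ at scale $\sqrt{2P}$.}
\end{equation}
To see this, write $w=\pi_pw_1$ and remove the condition $\pi_pw_1\in S_1$ by tiling. Then
treat $w_1z$ as a single variable with tame coefficients.

We can now prove the Type~$\mathrm I_2$ estimate. It makes no uniformity assumption on
$g_1$ or $g_2$.

\begin{prop}\label{I2}
There are $c,c'>0$, depending only on $\fa$, the $\lambda_j$ and the complexity of $\phi$,
such that the following holds with $P=Z^c$. For all squares $S_1,S_2\subset\{|z|\le Z\}$
and all $\fc'\subset\fc$ of finite index,
\[
\sum_{w\in\fb\cap S_1}\sum_{z\in\fc'\cap S_2}(\nu(w)-1)\Theta(wz)\ll Z^{4-c'}.
\]
\end{prop}
\begin{proof}
Take $N=Z^4$. Omit the terms with $wz=0$, which contribute $O(PZ^2)$, and call the rest
$\mathcal T(g_1,g_2,\phi)$. Suppose that $|\mathcal T|\ge\delta Z^4$. Rotating $\phi$, we
may assume that $\mathcal T>0$. Write $\Re\mathcal T(g,g_2,\phi)=Z^2\sum_xg(x)D(x)$ for
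real $g$. By the divisor bound, $|D|\le Z^{o(1)}\le1/\delta$. Hence $g=\delta D$ is
$1$-bounded, and Cauchy--Schwarz gives $\Re\mathcal T(g,g_2,\phi)\ga Z^4$.

So either the part of this sum with weight $1$ or the part with weight $\nu$ is large. In
the first case we use Proposition~\ref{balanced}. In the second we use \eqref{unbal} and
Proposition~\ref{control} with $\kappa=1/8$, which applies if $\theta$ is small in terms
of $c$. Either way $\nor g_{U^k[Y]}\ga1$. Equivalently,
$\Re\mathcal T(\psi,g_2,\phi)\ga Z^4$, where $\psi$ is the dual function of $g$ on
$\Z/\lceil5Y\rceil\Z$.

The function $\psi\circ\lambda_1$ is a correlation sequence, so we may absorb it into
$\phi$. Repeating the argument for $g_2$ gives $|\mathcal T(1,1,\phi')|\ga Z^4$, where the
complexity of $\phi'$ is bounded independently of $c$ and $\theta$. But if $c$ is small,
Lemma~\ref{sample} on $\fb\times\fc$ bounds this by $O(P^{-c''}Z^4)$ for some $c''>0$. This
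is a contradiction once $\theta$ is small enough.
\end{proof}

\subsection{Sums over prime ideals}
We return to the conventions of Section~\ref{sec2}. Let $\Lambda_\K$ be the von Mangoldt
function on ideals.

\begin{prop}\label{primes}
Let $r=2$. There is $\kappa>0$ such that the following holds for every $C_0$. Suppose that
\[
\Bigl|\sum_{\zeta\in\fa\cap\Omega}\Lambda_\K(\zeta\fa^{-1})\Theta(\zeta)\Bigr|\ge\delta N,
\]
where $\Omega$ is convex and $|\zeta|\ll\sqrt N$ on $\Omega$. Then one of the following
holds for some $\delta_1\le\delta$ with $\delta_1\ga1$.
\begin{enumerate}
\item $1_{\fm\fa}\Theta$ has linear bias $\delta_1$, for some ideal $\fm$ of norm $\la1$.
\item $\Theta$ has bilinear bias $\delta_1$ at a scale
$W\in[\delta_1^{-C_0},N^{1/4-\kappa}]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mu'$ be the M\"obius function on ideals, restricted to norms at most $X^{1/3}$ for a
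suitable $X\asymp N$. Heath-Brown's identity \cite{HB1} states that, on ideals of norm at
most $X$,
\[
\Lambda_\K=\sum_{j=1}^3(-1)^{j-1}\binom3j\,\mu'^{*j}*1^{*(j-1)}*\log .
\]
After partial summation and dyadic decomposition, our sum is at least $\delta^2N$ with
$\Lambda_\K$ replaced by a convolution of at most six $1$-bounded functions $\alpha_i$.
Each $\alpha_i$ is supported on norms in $[X_i,2X_i)$, and it is the indicator of an
interval of norms if $X_i>X^{1/3}$. Also $\prod X_i\ll N$. For any functions
$\alpha,\beta$ on ideals, splitting by ideal class gives
\begin{equation}\label{param}
\sum_{\zeta\in\fa\cap\Omega}(\alpha*\beta)(\zeta\fa^{-1})\Theta(\zeta)
=\frac1{|\OK^\times|}\sum_\fb\sum_{\substack{w\in\fb,\ z\in\fc\\ wz\in\Omega}}
\alpha(w\fb^{-1})\beta(z\fc^{-1})\Theta(wz).
\end{equation}

Let $\kappa=c'/64$, with $c'\le1$ as in Proposition~\ref{I2}, and let $T_0=\delta^{-C}$.
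Suppose that some subproduct of the $X_i$ lies in $[T_0,N^{1/2-3\kappa}]$. Then
\eqref{param} and tiling give a bilinear bias $\ga1$, with an exponent independent of $C$.
For large $C$ this is (2).

Otherwise each $X_i$ is less than $T_0$ or greater than $N^{1/2-3\kappa}$. The small ones
have product less than $T_0$, and there are one or two large ones. Fix the small
variables, at the cost of a factor $O(T_0)$, and call their product $\fm$. If there is one
large variable, we obtain (1), since an annulus is a difference of discs.

If there are two, then \eqref{param} gives a sum of $\Theta(wz)$ of size $\ga N$. Here
$w\in\fb$ and $z\in\fm\fc$ lie in annuli and satisfy $wz\in\Omega$. The radii of the
annuli lie between $N^{1/8}$ and $Z=N^{1/4+2\kappa}$, and their product is $O(\sqrt N)$.
Tile both annuli with squares of relative side $\eta$. The pairs of squares on which the
conditions are not constant contain $O(\eta N)$ points. Hence
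\[
\Bigl|\sum_{w\in\fb\cap S_1}\sum_{z\in\fm\fc\cap S_2}\Theta(wz)\Bigr|\ga N
\]
for some squares $S_1,S_2$. Since $Z^{4-c'}\le N^{1-c'/8}$, Proposition~\ref{I2} lets us
insert the weight $\nu(w)$. Now \eqref{unbal} gives (2), at a scale that is a small fixed
power of $N$.
\end{proof}

\subsection{Conclusion of the proof}\label{end}
We prove Theorem~\ref{unif} first for $F=\Lambda$ and then for $F$ as in \eqref{defF}. The
two arguments are written together.

In the second case write $f=f_0(ax^2+bxy+cy^2)$ with $\gcd(a,b,c)=1$. Embed $\Z^2$ in
$\K=\mathbb Q(\sqrt{b^2-4ac})$ by $\zeta=ax+\frac12(b+\sqrt{b^2-4ac})y$. The image has
finite index in the ideal $\fa$ that it generates. This ideal has norm $a$, so
$f=f_0\,\mathrm N(\zeta\fa^{-1})$. Fixed multiples $\lambda_j$ of the $\dot\ell_j$ are
integral on $\fa$. A function of $\ell_j$ is a function of $\lambda_j$ with comparable
Gowers norms, and the indicator of $\Z^2$ is a correlation sequence on $\fa$. If $r<2$, we
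add further forms with $g_j=1$. If $\epsilon=1$, then $f_0=1$, and
$\Lambda(f(\zeta))=\Lambda_\K(\zeta\fa^{-1})$ for all but $N^{1/2+o(1)}$ of the relevant
$\zeta$. We are thus in the setting of Section~\ref{plane}.

We claim that for every fixed $J$, if $R$ is a sufficiently large fixed power of
$1/\delta$, then
\begin{equation}\label{replace}
\Bigl|\sum_{n\in[X]}(F-F_R^\flat)(n)\phi(n)\Bigr|\le\delta^JN
\end{equation}
for all $X\le N$ and all correlation sequences $\phi$ of a given complexity. For
$F=\Lambda$ there is nothing to prove. Otherwise replace the factors $\Lambda(\ell_j)$ one
at a time, noting that $\phi\circ f$ is a correlation sequence. If \eqref{replace} failed,
Propositions~\ref{primes} and~\ref{control} would give
$\nor{\Lambda-\Lambda_R^\sharp}_{U^{k'}[Y]}\ga1$ for some bounded $k'$ and some
$Y\asymp\sqrt N$, with an exponent independent of $R$. This contradicts the case
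$F=\Lambda$ of the theorem.

Let $\delta=Q^{-c}$, where $c$ is so small that all the values of $R$ used below are at
most $Q$. The hypothesis $Q\ge(\log N)^C$ puts $\delta$ in the permitted range. Put
$g=(F-F_Q^\sharp)1_{[N]}$ and $g'=\delta g1_{|g|\le1/\delta}$. Suppose that
$\nor g_{U^j[N]}\ga1$ for some $2\le j\le k$, and let $\phi=\D_jg'$. Then
$\sum_ng(n)\phi(n)\ga N$, so $\phi$ correlates with $F_Q^\sharp$ or with $F$. We check that
Proposition~\ref{lower} applies in each case, with a power of $\delta$ in place of
$\delta$.

\emph{Correlation with $F_Q^\sharp$.} By \eqref{m2} and the Gowers--Cauchy--Schwarz
inequality, $\phi$ correlates with $F_R^\sharp$ for some $R\la1$. Hence
$\nor\phi_*\ga1$.

\emph{Correlation with $F=\Lambda$.} Apply Vaughan's identity with parameters $N^{1/3}$.
It gives a sum $\sum_{a\asymp U}|\sum_{b\le N/a}\beta(b)\phi(ab)|\ga N$ with $\beta$ tame
and $U\ll N^{2/3}$, where $\beta\in\{1,\log\}$ unless $U\gg N^{1/3}$. If $U$ exceeds a
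large power of $1/\delta$, tiling gives \eqref{typeII}. If not, fixing $a$ gives
$\nor\phi_*\ga1$.

\emph{Correlation with $F$ as in \eqref{defF}.} By \eqref{replace}, $\phi$ correlates with
$F_R^\flat$ for some $R\la1$. Expand the factors $\Lambda_R^\sharp$ and use the pigeonhole
principle. We find a class $\zeta_0+q\fa$, with $q\la1$, such that
$\Theta=1_{\zeta_0+q\fa}\cdot\phi\circ f$ satisfies
\[
\Bigl|\sum_{f(\zeta)\le N,\ \text{all }\ell_i(\zeta)>0}
\Lambda_\K(\zeta\fa^{-1})^\epsilon\,\Theta(\zeta)\Bigr|\ga N .
\]
By Proposition~\ref{primes} if $\epsilon=1$, and trivially if $\epsilon=0$, there are two
possibilities.
\begin{itemize}
\item After refining the class, $\Theta$ has linear bias $\ga1$.
\item $\Theta$ has bilinear bias $\delta_1\le1/q$, with $\delta_1\ga1$, at a scale
$W\le N^{1/4}$ that exceeds any prescribed power of $1/\delta_1$.
\end{itemize}
The first implies the second, by Lemma~\ref{sample} with $L_p=\pi_p\fa$ and tiling. In
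\eqref{bil}, restrict $z$ to one class modulo $q\fc$, so that the congruence condition
involves only $w$. Since $f(wz)=f_0\,\mathrm N(w\fb^{-1})\,\mathrm N(z\fc^{-1})$, grouping
$w$ and $z$ by their norms gives \eqref{typeII} with tame coefficients.

We may therefore apply Proposition~\ref{lower} for $j=k,k-1,\dots,2$ in turn. If
Theorem~\ref{unif} failed, this would give $\nor g_*\ga1$, with the maximum attained at a
modulus $q\la1$. That contradicts \eqref{replace} and \eqref{m3} when $J$ and $R$ are large
enough. The proof of Theorem~\ref{unif} is complete. \qed

\appendix
\section{Analysis of the local factors}\label{appA}
We prove Lemma~\ref{model}. Let $\chi$ be the quadratic character of $\K$. We first show
that
\begin{equation}\label{ubound}
|u_{p^j}(n)|\ll(p^j,n)/p^j .
\end{equation}
This is clear for $F=\Lambda$. For $j=1$ and large $p$, the conic $f=n$ has $O(p)$ points
modulo $p$. If $p\nmid n$ it has $p+O(1)$ points, and $O(1)$ of them lie on any line. This
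gives \eqref{ubound} for $j=1$. For $j\ge2$,
\[
m_pu_{p^j}(n)=\sum_{a\bmod p^j,\ p\nmid a}S(a)e(-an/p^j),\qquad
S(a)=\E_{\bx\bmod p^j}\gamma_p(\bx)e(af(\bx)/p^j).
\]
For large $p$, only the class $\bx\equiv0\bmod p$ contributes to $S(a)$. Thus
$S(a)=\gamma_p(0)(\chi(p)/p)^j$, and \eqref{ubound} follows from the usual bound for
Ramanujan sums. For the finitely many other primes, the Gauss sum bound gives
$S(a)\ll p^{-j}$. Moreover $S(av^2)=S(a)$ for $v\equiv1\bmod p$, so $S(a)$ depends only on
$a\bmod p^3$. Hence $u_{p^j}$ is bounded, and for $j\ge3$ it is supported on multiples of
$p^{j-3}$. This proves \eqref{ubound}, and it follows that $F_Q^\sharp$ is tame.

Next, for large $p$ we have $\E_\bx\Lambda_p(f)=1-\chi(p)/p$ and
$\E_\bx\Lambda_p(\ell_j)=1$. Any two of $f,\ell_1,\dots,\ell_r$ have $O(1)$ common zeros
modulo $p$. Therefore, for every nonempty set $I$,
\begin{equation}\label{two}
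\E_{\bx\bmod p}\Lambda_p(f(\bx))^\epsilon\prod_{j\in I}(\Lambda_p(\ell_j(\bx))-1)\ll p^{-2}.
\end{equation}
In particular $m_p=1-\epsilon\chi(p)/p+O(p^{-2})$, so $c_F$ is well defined.

\emph{Proof of \eqref{m1} and \eqref{m2}.} Let $\mathcal A(q_1,\dots,q_t)$ be the mean of
the periodic function $\prod_iu_{i,q_i}(\psi_i(n))$. It is multiplicative. Consider a tuple
of powers of $p$ with largest exponent $j\ge1$. For large $p$ the values $\psi_i(n)$ are
uniform and pairwise independent modulo $p^j$. So the mean vanishes if only one exponent is
positive, and otherwise it is $O(j^2p^{-j-1})$ by \eqref{ubound}. For bounded $p$ the same
bound follows directly from \eqref{ubound}. Consequently
\[
\sum_{q_1,\dots,q_t}|\mathcal A(q_1,\dots,q_t)|\operatorname{lcm}(q_1,\dots,q_t)^{1/2}\ll1 .
\]
It also follows that $\beta_p$ exists, and that
\[
\beta_p=\prod_im_{i,p}\sum_{j_1,\dots,j_t\ge0}\mathcal A(p^{j_1},\dots,p^{j_t})
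=(1+O(p^{-2}))\prod_im_{i,p}.
\]
By counting lattice points, the left side of \eqref{m1} is
\[
\Vol(K)\prod_ic_{F_i}\sum_{q_i\le Q}\mathcal A(q_1,\dots,q_t)+O(Q^{O(1)}N^{d-1}).
\]
Completing the sum proves \eqref{m1}. The same computation for the system
$(x+\omega\cdot h)_{\omega\in\{0,1\}^k}$, with all moduli in $(R,Q]$, proves \eqref{m2}.

\emph{Proof of \eqref{m3}.} The function $u_{q'}$ has mean zero on each class modulo $q$
unless $q'\mid q$. So the sum of $F_Q^\sharp$ is $X\mathcal M(b,q)+O(Q^{O(1)})$. For
$F=\Lambda$, \eqref{m3} now follows from the Siegel--Walfisz theorem, or from its
power-saving form under (Z).

For $F$ as in \eqref{defF} we need the following estimate. Let $c(\bx)$ be $1$-bounded
with period $h\le R^{O(1)}$, and let $\Omega\subset\{f\le N\}$ be convex. Then
\begin{equation}\label{mitsui}
\sum_{\bx\in\Z^2\cap\Omega}\Lambda(f(\bx))^\epsilon c(\bx)
=\area(\Omega)\,\E_{\bx\bmod h}\bigl[\Lambda_h(f(\bx))^\epsilon c(\bx)\bigr]
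\prod_{p\nmid h}\E_{\bx\bmod p}\Lambda_p(f(\bx))^\epsilon+O(N/R).
\end{equation}
For $\epsilon=0$ this is lattice point counting. For $\epsilon=1$ we use Mitsui's prime
number theorem \cite{Mit}; see also \cite{Kai}. It states that for $h\le(\log N)^A$ and any
generator $\zeta_0$ of the $\OK$-module $\fa/h\fa$,
\[
\sum_{\zeta\in(\zeta_0+h\fa)\cap\Omega}\Lambda_\K(\zeta\fa^{-1})
=\frac{\area(\Omega)}{\operatorname{covol}(\fa)\,L(1,\chi)\,|(\OK/h\OK)^\times|}
+O_A(N(\log N)^{-A}).
\]
Take $h$ to be a multiple of $[\fa:\Z^2]$ and sum over $\zeta_0$. The Euler product for
$L(1,\chi)$ then gives \eqref{mitsui}.

Apply \eqref{mitsui} with $\Omega=\{f\le X,\ \text{all }\ell_j>0\}$, whose area is
$F^{(\infty)}X+O(\sqrt N)$. Take
\[
c(\bx)=1_{f(\bx)\equiv b\bmod q}\prod_j\prod_{p\mid q_j}(\Lambda_p(\ell_j(\bx))-1)
\]
for squarefree $q_j\le R$; the error in \eqref{mitsui} may be taken smaller than $N$ by any
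fixed power of $R$. The main terms factor over primes. After dividing by
$\E\Lambda_p(f)^\epsilon$, the factor at $p\mid q_1\cdots q_r$ is at most $1$ in modulus,
and it is $O(p^{-2})$ if $p\nmid q$, by \eqref{two}. So the tuples with $\max q_j>R$ may be
included at a cost
\[
\ll NR^{-1/2}\prod_{p\mid q}2^rp^{1/2}\ll qR^{-1/2}N .
\]
In the completed sum, the factor at $p\nmid q$ is $m_p$, and the factor at $p^j\|q$ is
$p^{-j}F^{(p^j)}(b)$. The main term is therefore $X\mathcal M(b,q)$, as required. \qed

\section{Concatenation}\label{appB}
We prove Lemma~\ref{concat}, following the method of \cite{KKL}. Let
$(\mu_1,\dots,\mu_j)$ be a random tuple of measures with $j\ge2$, and let
$(\mu_1',\dots,\mu_j')$ be an independent copy. We claim that
\begin{equation}\label{double}
\bigl(\E\nor g^{2^j}_{\mu_1,\dots,\mu_j}\bigr)^2\le
\E\nor g^2_{\mu_1,\dots,\mu_{j-1},\,\mu_1',\dots,\mu_{j-1}',\,\mu_j*\mu_j'} .
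\end{equation}
Put $h_i=y_i^1-y_i^0$, where $y_i^0,y_i^1$ have law $\mu_i$, and define $h_i'$ likewise. By
Cauchy--Schwarz in $x$, the left side is at most
\[
\E\prod_{\omega\ne0}g(x+\omega\cdot h)\,g(x+\omega\cdot h').
\]
Translate $x$ by $\sum_{i<j}(y_i^0+y_i'^0)$. Apart from the two factors with $\omega=e_j$,
every factor is independent of some $y_i^0$ or $y_i'^0$ with $i<j$. Applying \eqref{box} in
these variables, followed by H\"older's inequality, proves \eqref{double}.

Write $G$ also for the uniform measure. We prove by induction on $m\ge0$ that the
conclusion of the lemma follows from the weaker hypothesis
$\E\nor g_{G,b_1[H],\dots,b_m[H]}\ga1$. The case $m=0$ is trivial. Let $n>L$ be a power of
two. Iterating \eqref{double} gives
\[
\E\nor g_{\mathcal B_1,\dots,\mathcal B_n,\mu}\ga1,\qquad
\mathcal B_i=(G,b_1^{(i)}[H],\dots,b_{m-1}^{(i)}[H]),\quad
\mu=b_m^{(1)}[H]*\dots*b_m^{(n)}[H],
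\]
where the $b^{(i)}$ are independent copies of $b$.

The quantity $\E\sum_x\mu(x)^2$ is the probability that
$\sum_ib_m^{(i)}h_i\equiv0\bmod M$, where each $h_i$ is a difference of two random elements
of $[H]$. All the $h_i$ vanish with probability $H^{-n}\le1/(DH)$. In any other solution,
at least two terms are nonzero. A term equals a given $x\neq0$ with probability at most
$2\tau(|x|)/(\delta DH)$. Conditioning on the other terms and using Cauchy--Schwarz, we get
$\E\sum_x\mu(x)^2\la1/M$.

The same bound holds for the law of a difference of two samples from $\mu$. One more
application of Cauchy--Schwarz therefore replaces $\mu$ by $G$. The blocks $\mathcal B_i$
are independent. We may thus replace them, one at a time, by boundedly many copies of $G$:
apply the induction hypothesis to the derivatives of $g$ in all the other directions. \qed

\section{Counting the parabolas}\label{appC}
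We prove Lemma~\ref{count}. Since $Z=\delta^3B^3$, the desired bound is
$\sum\mathcal W^2\la B^{12}$. We use the following standard fact several times: if the
vectors of length at most $P$ in a lattice span a sublattice of rank $j$ and covolume
$\Delta$, then they number $O(P^j/\Delta)$.

\subsection{Removing atypical pairs}
The pairs with $a=0$ number $O(Z^4)=O(\delta^3Z^3B^3)$. If $a\ne0$ has content $c(a)$, then
$m$ lies in an integer lattice of rank three and covolume $\asymp|a|/c(a)$. So there are
$O(Z^3c(a)/|a|)$ choices for $m$. Since $\sum_ac(a)^2/|a|^2\ll B^2$, any set of $\rho B^4$
nonzero vectors $a$ accounts for $O(\rho^{1/2}Z^3B^3)$ pairs. In particular
$|\cS|\ll Z^3B^3$.

Write $\iota^2=\sigma_1\iota-\sigma_2$, $k=q(a)$ and $y=\ip a{\iota a}$. Then
$2q(\iota a)=\sigma_1y-2\sigma_2k$. Let $I(a)$ be the index of $\Z a+\Z\iota a$ in
$\K a\cap\cV$. We retain only those $a$ with
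\begin{equation}\label{typical}
|y|\ge\eta B^2,\qquad|4\sigma_2k-\sigma_1y|\ge\eta B^2,\qquad I(a)\le1/\eta .
\end{equation}
The first two quantities are nondegenerate bilinear forms in the two components of $a$, so
these conditions fail for $O(\eta^{1/2}B^4)$ vectors. For the third, note that
$I(a)\asymp\mathrm N\mathfrak d$, where $\mathfrak d$ is the ideal of largest norm with
$a\in\mathfrak d\cV$. A given $\mathfrak d$ accounts for $O(B^4/\mathrm N\mathfrak d^2)$
nonzero vectors.

The Gram determinant of $a,\iota a$ is $-(y^2-2\sigma_1ky+4\sigma_2k^2)$. It is nonzero
because $\sigma_1^2<4\sigma_2$. Finally we remove the pairs for which the Gram determinant
of $m,a,\iota a$ vanishes. For given $a$ this is a nontrivial quadratic equation in $m$, on
a lattice with a basis of vectors of length $O(B)$. So it removes a proportion $O(B/Z)$.
Altogether we have removed $O(\delta^3Z^3B^3)$ pairs.

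\subsection{Reduction to one pair of directions}
Take $a,\tilde a$ satisfying \eqref{typical}, with $q(a)=q(\tilde a)=k$, and put
$\tilde y=\ip{\tilde a}{\iota\tilde a}$. Let $\mathcal N(a,\tilde a)$ count the
$(m,\tilde m)$ such that $(m,a)$ and $(\tilde m,\tilde a)$ are retained,
$q(m)=q(\tilde m)$ and $\ip ma=\ip{\tilde m}{\tilde a}$. Then
$\sum\mathcal W^2=\sum_{a,\tilde a}\mathcal N(a,\tilde a)$. Put
\[
d=\gcd(y,\tilde y),\qquad
\Delta=\tfrac12(y-\tilde y)\bigl(2\sigma_2k(y+\tilde y)-\sigma_1y\tilde y\bigr).
\]
We shall prove that
\begin{equation}\label{pair}
\mathcal N(a,\tilde a)\la\min\bigl(B^8,\ dB^{12}/|\Delta|\bigr).
\end{equation}

This implies the lemma. Indeed, $(k,y)$ determines the nonzero product of the two
components of $a$, and so it determines $a$ up to $Z^{o(1)}$ choices. The same holds for
$\tilde a$. Fix $(k,y)$, which can be done in $O(B^4)$ ways. As a polynomial in $\tilde y$,
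$\Delta$ has degree at most two and vanishes at $y$, where its derivative is $\ga B^4$ in
modulus by \eqref{typical}. Hence $|\Delta|\ga B^4\operatorname{dist}(\tilde y,\mathcal R)$,
where $\mathcal R$ is its set of roots. The sum of \eqref{pair} over $\tilde y$ is
therefore
\[
\la B^8\sum_{d\mid y}\ \sum_{\tilde y\ll B^2,\ d\mid\tilde y}
\min\Bigl(1,\frac d{\operatorname{dist}(\tilde y,\mathcal R)}\Bigr)\la B^8,
\]
as required.

For the first bound in \eqref{pair}, choose $m$ in one of $\la Z^3/B\le B^8$ ways. Project
$\tilde m$ to the $q$-orthogonal complement of $\tilde a,\iota\tilde a$. The other component
of $\tilde m$ is determined, and so is the value of $q$ at the projection. This value is
nonzero, by our last removal. After clearing denominators, we are counting representations
of a nonzero integer by a nondegenerate binary form, with all quantities of size
$Z^{O(1)}$. There are $Z^{o(1)}$ of these.

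It remains to prove the second bound when $\Delta\ne0$.

\subsection{Passing to Lagrangian planes}
Give $\cV\oplus\cV$ the form $q(m)-q(\tilde m)$. This lattice is even and unimodular of
signature $(4,4)$, and $\ba=(a,\tilde a)$ is isotropic. Hence
\[
\mathcal L=\{\bm\in\cV\oplus\cV:\ip\bm\ba=0\}\big/\bigl(\mathbb Q\ba\cap(\cV\oplus\cV)\bigr)
\]
is even and unimodular of signature $(3,3)$. By the classification of such lattices
\cite[Chapter V]{Ser}, it is isomorphic to $\wedge^2\Z^4$ with the Pfaffian form.

The Euclidean norm on $\cV\oplus\cV$ is a majorant of the form, meaning that
$|\bm|^2=\ip\bm{s\bm}$ for an isometric involution $s$. Restricting $s$ to the orthogonal
complement of $\ba$ and $s\ba$ shows that the quotient norm on $\mathcal L$ is also a
majorant. The group $\mathrm{SL}_4(\R)$ maps onto the identity component of
$\mathrm O(3,3)$, which acts transitively on majorants. We may therefore identify
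$\mathcal L$, with both its form and its norm, with $\wedge^2\Gamma$ for some lattice
$\Gamma\subset\R^4$ of covolume one.

A nonzero element of $\mathcal L$ has length $\gg1/B$. So every rank two sublattice of
$\Gamma$ has covolume $\gg1/B$. By Minkowski's second theorem, every rank three sublattice
has covolume $\gg B^{-3/2}$.

For $\bm=(m,\tilde m)$ put $l(\bm)=\ip m{\iota a}$ and
$\tilde l(\bm)=\ip{\tilde m}{\iota\tilde a}$. The vector
$\bv=(\tilde y\iota a,\,y\iota\tilde a)$ satisfies
\[
\ip\bm\bv=\tilde y\,l(\bm)-y\,\tilde l(\bm),\qquad\ip\ba\bv=0,\qquad
\ip\bv\bv=2\Delta,\qquad|\bv|\ll B^3 .
\]
Let $c$ be the content of the class of $\bv$ in $\mathcal L$. Clearly $d\mid c$. As $\cV$
is unimodular, the image of $m\mapsto(\ip ma,\ip m{\iota a})$ has index $I(a)$ in $\Z^2$,
and so it contains $(0,I(a))$. Thus $c\mid\tilde yI(a)$, and similarly
$c\mid yI(\tilde a)$. Hence $d\le c\la d$.

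Define a primitive integral alternating form on $\Gamma$ by
$\alpha(\bp,\br)=\ip{\bp\wedge\br}\bv/c$. Its Pfaffian is $\pm\Delta'$, where
$\Delta'=\Delta/c^2$. Its operator norm satisfies $\nor\alpha\ll B^3/c$, so
\begin{equation}\label{sing}
|\alpha(\bp,\cdot)|\ge\frac{|\Delta'|}{\nor\alpha}|\bp|\gg\frac{|\Delta|}{cB^3}|\bp| .
\end{equation}

We also need the following fact: a nonzero element of $\mathcal L$ orthogonal to $\bv$ has
length $\ga1/d$. If $\bn$ represents such an element, then $y\mid d\,l(\bn)$. So
$\bn'=d\bn-(d\,l(\bn)/y)\ba$ is a nonzero integer vector with $l(\bn')=0$. Since $l$ has
norm $O(B)$ and $|l(\ba)|\ga B^2$, for real $\vartheta$ we have both
$|\bn'-\vartheta\ba|\ga|\vartheta|B$ and $|\bn'-\vartheta\ba|\ge1-O(|\vartheta|B)$. So
$\bn'$ is at distance $\ga1$ from $\R\ba$, which proves the fact.

\subsection{Short vectors}
For each positive $h\mid\Delta'$, let
$\Gamma_h=\{\bp\in\Gamma:\alpha(\bp,\Gamma)\subset h\Z\}$. The elementary divisors of
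$\alpha$ are $1,1,|\Delta'|,|\Delta'|$, so $\Gamma/\Gamma_h\cong(\Z/h\Z)^2$.

\smallskip\noindent\textbf{Claim.} \emph{Let $P\ll Z^{1/2}$. If the vectors of $\Gamma_h$
of length at most $P$ are not all collinear, then they number $\la P^2Z/h$.}

\begin{proof}
Consider the sublattice that they span. If it has rank four, the number is $O(P^4/h^2)$.
If it has rank three, the image of its saturation in $(\Z/h\Z)^2$ has cyclic quotient, and
hence order at least $h$. The covolume is then $\gg hB^{-3/2}$, and the number is
$O(P^3B^{3/2}/h)$. Both bounds are acceptable.

Suppose that the rank is two. Let $\bp,\br$ be a basis and put $\mu=|\bp\wedge\br|$. It
suffices to show that $\mu\ga h/B^3$. If $\alpha(\bp,\br)\ne0$, then
$h\le|\alpha(\bp,\br)|\ll B^3\mu$.

If $\alpha(\bp,\br)=0$, let $\mu_0\le\mu$ be the covolume of the saturation. By the fact
above, $\mu_0\ga1/d$. The functionals $\alpha(\bp,\cdot)/h$ and $\alpha(\br,\cdot)/h$ are
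independent elements of the dual lattice $\Gamma^*$, and they annihilate $\bp$ and $\br$.
This annihilator in $\Gamma^*$ also has covolume $\mu_0$, so
$\nor\alpha^2\mu/h^2\ge\mu_0$. Multiplying by $\mu\ge\mu_0$ gives
$\mu\ge h\mu_0/\nor\alpha\ga hc/(dB^3)\ge h/B^3$.
\end{proof}

\subsection{Completion of the count}
A vector $\bm$ counted by $\mathcal N(a,\tilde a)$ is isotropic and orthogonal to $\ba$,
and it satisfies $l(\bm)=\tilde l(\bm)=0$. Since $l(\ba)\neq0$, it is determined by its
class in $\mathcal L$, and this class is nonzero. Being isotropic, the class is
decomposable in $\wedge^2\Gamma$. Attach to $\bm$ a shortest nonzero vector $\bp$ of
$\Gamma$ in the corresponding plane. Then $\bp$ is primitive. The primitive part of the
class has length $\gg|\bp|^2$, so $|\bp|\ll Z^{1/2}$. The class lies in the rank two
lattice
\[
\mathcal L_\bp=\{\bp\wedge\br:\ \br\in\Gamma,\ \alpha(\bp,\br)=0\}.
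\]
Write $\alpha(\bp,\Gamma)=h\Z$ with $h>0$, so that $h\mid\Delta'$ and $\bp\in\Gamma_h$. The
covolume of $\mathcal L_\bp$ is $|\bp|\,|\alpha(\bp,\cdot)|/h$. The classes attached to
$\bp$ are either collinear or span a sublattice of rank two. By \eqref{sing}, their number
is
\begin{equation}\label{perp}
\ll\frac Z{|\bp|^2}+\frac{Z^2hcB^3}{|\bp|^2|\Delta|}.
\end{equation}
It is also $O(Z^2)$, because the vectors $\bm$ attached to $\bp$ are integer points in a
plane.

Fix one of the $Z^{o(1)}$ divisors $h$. At most two primitive $\bp$ are parallel to a
chosen shortest vector of $\Gamma_h$, and they contribute $O(Z^2)$. The others have length
$\gg B^{-1/2}$, so they fall into $O(\log Z)$ dyadic ranges, and the Claim applies to each
range. Together with \eqref{perp} and $|\Delta|\ll B^6$, this gives
\[
\mathcal N(a,\tilde a)\la Z^2+\frac{Z^3cB^3}{|\Delta|}\la\frac{dB^{12}}{|\Delta|}.
\]
This proves \eqref{pair}, and with it Lemma~\ref{count}. \qed

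\end{document}
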